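\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemm}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\im}{\mathrm{i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\h}{\mathfrak h}
\newcommand{\Cone}{\mathscr P}
\newcommand{\bS}{\boldsymbol S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Lm}{\mathcal L}
\newcommand{\Rm}{\mathcal R}

\title{\bfseries Ground state of one-dimensional Heisenberg antiferromagnets with half-odd-integer spin}
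\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Haldane predicted that the antiferromagnetic Heisenberg chain is critical when its spin is half an odd integer. The Lieb--Schultz--Mattis theorem leaves open the alternative that the ground state dimerizes and has a spin gap. We exclude this alternative under periodic boundary conditions, for every half-odd-integer spin, on the chain and on all ladders with an odd number of legs. On a ring of length $L$, the lowest excitation is a triplet with energy of exact order $1/L$. Every infinite-volume limit of the ground states is pure and gapless, and its spin correlation obeys upper and lower power-law bounds. The proof combines reflection positivity with a second cone preserved by the heat semigroup, that of Lee--Yang vectors.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and summary of the results}

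\subsection{Overview}

Haldane \cite{Hal} predicted that the chain
\[
H=\sum_x \bS_x\cdot\bS_{x+1}
\]
behaves in two different ways according to the spin $S$. For integer $S$ it should have a gap. For $S=1/2,3/2,5/2,\dots$ it should have gapless spin excitations and power-law correlations. The latter behavior is also expected of spin-$1/2$ ladders with an odd number of legs \cite{DR}. On the integer side, a uniform gap was recently proved for open spin-one chains with boundary fields \cite{OAI}. This paper concerns the half-odd-integer side.
\smallskip

The known results there are dichotomies. Lieb, Schultz and Mattis \cite{LSM} and Affleck and Lieb \cite{AL} showed that the ground state cannot be both unique and gapped. Aizenman and Nachtergaele \cite{AN} showed that either correlations decay slowly or translation invariance is broken. These theorems do not say which alternative occurs. Dimerization does occur in closely related chains, including reflection positive ones \cite{AN,ADW}. For the $S=1/2$ chain one can use the Bethe ansatz or a planar random-cluster model \cite{ADW}. Neither tool is available for $S\ge3/2$ or for ladders, and we know of no earlier proof that selects the critical alternative in these cases. See \cite{Tas} for background.
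\smallskip

We prove that the critical alternative holds. Our formulation of reflection positivity follows the work of Miyao, Okida and Tominaga \cite{MOT} on fermion-phonon chains. They transform one sublattice and then place the ground state in several cones at once, by checking that each factor of the heat semigroup preserves each cone. One cone gives uniqueness. Another, the cone of positive Hilbert--Schmidt operators on half of the system, expresses reflection positivity and leads to an energy inequality. We use both, and we add a third cone, which is not convex. It shows that no correlation decays more slowly than the spin correlation. Reflection positivity shows that the spin correlation does decay. Together they leave no room for dimer order.
\smallskip

The third cone comes from the Lee--Yang theorem of Asano \cite{Asa} and Suzuki and Fisher \cite{SF}. Lee--Yang vectors were studied in \cite{WBGL}, and the Lee--Yang property was used in \cite{RT,BGLW} to prove a gap proportional to an external field. Those bounds vanish at zero field, which is the case treated here. Domination by the two-point function is an idea of Simon \cite{Sim}, who derived it for scalar fields from the FKG inequality. Reflection positivity of the antiferromagnet and its energy inequality go back to \cite{DLS,KLS}, and the absence of N\'eel order in one dimension to \cite{Sha}. The new step is the factorization inequality of Proposition \ref{Fact}, together with its consequences.

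\subsection{Heisenberg antiferromagnets}

Let $\Lambda=\Lambda_+\cup\Lambda_-$ be a finite connected bipartite graph with $|\Lambda_+|=|\Lambda_-|$. Put $\epsilon_p=\pm1$ for $p\in\Lambda_\pm$. Each vertex carries a spin $\bS_p=(S^1_p,S^2_p,S^3_p)$ of size $S\in\{1/2,1,3/2,\dots\}$. The Hamiltonian is
\begin{equation}\label{Ham}
H=\sum_{\{p,q\}}J_{pq}\,\bS_p\cdot\bS_q ,\qquad J_{pq}>0,
\end{equation}
where the sum runs over the edges. We write $E_0$ for its lowest eigenvalue and set $\bar H=H-E_0$. Two conditions will be used.

\begin{description}
\item[(A)] $\Lambda=\Z_L\times\Gamma$, where $L\ge4$ is even and $\Gamma$ is a connected bipartite graph with $n$ vertices. The couplings equal $1$ on the legs $\{(x,j),(x+1,j)\}$. The couplings inside the rung $\{x\}\times\Gamma$ do not depend on $x$.
\item[(B)] $2nS$ is odd.
\end{description}
The chain is the case $n=1$. Under {\bf (A)} we put
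\[
m_x=\sum_{j\in\Gamma}S^3_{x,j},\qquad N_x=\sum_{j\in\Gamma}\epsilon_{x,j}S^3_{x,j},\qquad m(\theta)=\sum_x\theta_xm_x .
\]
Unless stated otherwise, $c$, $C$ and $\eta$ are positive constants that depend only on $n$ and $S$. The values of $c$ and $C$ may change from line to line.

\subsection{Principal questions}

By a \emph{cone} we mean a closed set of vectors that is invariant under multiplication by nonnegative numbers. As in \cite{MOT}, we write $A\unrhd0$ w.r.t.\ a cone $\Cone$ if $A\Cone\subseteq\Cone$. This property passes to products and limits. If $e^{-\beta H}\unrhd0$ for all $\beta\geq 0$, the ground state is unique, and $\Cone$ is not orthogonal to it, then $\Cone$ contains a ground state: apply $e^{-\beta\bar H}$ and let $\beta\to\infty$. We use this principle to answer two questions.

\begin{description}
\item[Q.\,1.] Can an excitation lie below the lowest triplet?
\item[Q.\,2.] Under {\bf (B)}, does the ground state dimerize, or is it critical?
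\end{description}

\subsection{Background positivity}

Let $\mathcal U$ rotate the spins of $\Lambda_-$ by $\pi$ about the $2$-axis. It plays the part of the hole-particle transformation in \cite{MOT}. We have
\begin{equation}\label{Htilde}
\tilde H=\mathcal UH\mathcal U^{-1}=-\sum_{\{p,q\}}J_{pq}\big\{S^1_pS^1_q+(\im S^2_p)(\im S^2_q)+S^3_pS^3_q\big\}.
\end{equation}
In the standard product basis the matrices $S^1,\im S^2,S^3$ are real, and the off-diagonal entries of $\tilde H$ are nonpositive. Let $\Omega$ be the basis vector with $S^3_p=S$ for all $p$.

\begin{Prop}[Marshall, Lieb--Mattis \cite{LM}]\label{MLM}
The normalized ground state $\psi$ of $H$ is unique up to a phase and has total spin $0$. The phase can be chosen so that $\tilde\psi=\mathcal U\psi$ has nonnegative coefficients and $\la\Omega|\tilde\psi\ra>0$.
\end{Prop}

For $\tau\geq0$ we write
\[
\la A\ra=\la\psi|A\psi\ra,\qquad \la A;A'\ra_\tau=\la Ae^{-\tau\bar H}A'\ra-\la A\ra\la A'\ra .
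\]
Double brackets denote the same quantities for $\tilde\psi$ and $\tilde H$. Rotation invariance gives
\begin{equation}\label{SU2}
\la S^i_p\ra=0,\qquad \la S^i_p;S^k_q\ra_\tau=\delta_{ik}\la S^3_p;S^3_q\ra_\tau .
\end{equation}
In particular $\epsilon_p\epsilon_q\la S^3_pS^3_q\ra=\lla S^1_pS^1_q\rra\ge0$. Under {\bf (A)} we define
\begin{equation}\label{DefG}
G(r)=\la N_0N_r\ra=\sum_{j,k\in\Gamma}\big|\la S^3_{0,j}S^3_{r,k}\ra\big| .
\end{equation}
For the chain, $G(r)=\frac13(-1)^r\la\bS_0\cdot\bS_r\ra$.

\subsection{Reflection positivity}

For a real function $f$ on $\Lambda$, let
\[
Q(f)=\sum_{x,j}f_{x,j}\big(S^3_{x,j}+S^3_{x+1,j}\big).
\]
The first two parts of the next theorem are essentially known \cite{DLS,KLS}. We prove all three in Section \ref{SecRP}.

\begin{Thm}\label{ThmRP}
Assume {\bf (A)}.
\begin{itemize}
\item[\rm(i)] If $r$ is odd and $1\le r\le s\le L-r$, then $G(s)\le G(r)$.
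\item[\rm(ii)] $Q(f)\le\bar H+\frac12\|f\|_2^2$ for every $f$.
\item[\rm(iii)] There is $\eta\in(0,1)$ such that $G(r)\le Cr^{-\eta}$ for $1\le r\le L/2$.
\end{itemize}
\end{Thm}

\subsection{The Lee--Yang cone and the lowest excitation}

The third cone is defined in Section \ref{SecLY}. It gives the following.

\begin{Thm}\label{ThmDom}
Let $A$ and $A'$ be supported in $X\subseteq\Lambda$ and $Y\subseteq\Lambda$, respectively. For all $\tau\ge0$,
\[
|\la A;A'\ra_\tau|\le C_{A,A'}\max_{p\in X,\,q\in Y}|\la S^3_p;S^3_q\ra_\tau| .
\]
The constant depends only on $S$, $|X|$, $|Y|$, $\|A\|$ and $\|A'\|$.
\end{Thm}

Let $\gamma$ be the distance from $E_0$ to the rest of the spectrum of $H$. Let $E_{\rm t}$ be the lowest energy of a state of total spin $1$. The next theorem answers {\bf Q.\,1}.

\begin{Thm}\label{ThmGap}
\begin{itemize}
\item[\rm(i)] For every Hamiltonian \eqref{Ham}, $\gamma=E_{\rm t}-E_0$.
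\item[\rm(ii)] Under {\bf (A)}, $\gamma\ge 2/(nL)$.
\item[\rm(iii)] Under {\bf (A)} and {\bf (B)},
\[
\frac{2}{nL}\le\gamma=E_{\rm t}-E_0\le\frac{4\pi^2nS(S+1)}{3L}.
\]
\end{itemize}
\end{Thm}

\begin{rem}
The upper bound on $\gamma$ is that of \cite{LSM,AL}. In a dimerized system it is accounted for by a second singlet, while $E_{\rm t}-E_0$ stays of order one. Part (i) rules this out. Part (ii) holds for all spins and includes tori of even side length in every dimension, where it reads $\gamma\ge2/|\Lambda|$.
\end{rem}

\begin{Ex}
For the spin-$3/2$ chain, $2/L\le E_{\rm t}-E_0\le5\pi^2/L$. For the three-leg spin-$1/2$ ladder with arbitrary positive rung couplings, $2/(3L)\le E_{\rm t}-E_0\le3\pi^2/L$.
\end{Ex}

\subsection{Infinite chain}

Fix $\Gamma$ and the rung couplings. Let $\omega$ be any weak-$*$ limit point of the states $\la\cdot\ra$ as $L\to\infty$ through even values. It is a ground state on $\Z\times\Gamma$ and is invariant under translation by one rung. Let $\Omega_\omega$ and $H_\omega\ge0$ be its GNS vector and Hamiltonian, and put $G_\omega(r)=\omega(N_0N_r)$.

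\subsubsection{Absence of dimerization}

\begin{Thm}\label{ThmPure}
Assume {\bf (A)}.
\begin{itemize}
\item[\rm(i)] Let $A,A'$ be local operators and let $A'_r$ be the translate of $A'$ by $r\ge1$ rungs. Then
\[
|\omega(AA'_r)-\omega(A)\omega(A')|\le C_{A,A'}\,r^{-\eta}.
\]
\item[\rm(ii)] $\ker H_\omega=\C\Omega_\omega$, and $\omega$ is pure.
\end{itemize}
\end{Thm}

Thus $\omega$ has no dimer long-range order and is not a mixture of states that break translation invariance.

\subsubsection{Criticality}

Our answer to {\bf Q.\,2} is completed by the following theorem.

\begin{Thm}\label{ThmCrit}
Assume {\bf (A)} and {\bf (B)}.
\begin{itemize}
\item[\rm(i)] $H_\omega$ has no gap above $0$. More precisely, there is a site $p$ such that the spectral measure of $S^3_p\Omega_\omega$ charges $(0,\varepsilon)$ for every $\varepsilon>0$.
\item[\rm(ii)] $\sum_{r\ge1}rG_\omega(r)=\infty$.
\item[\rm(iii)] For every odd $r\geq1$, $\ c\,r^{-4}\le G_\omega(r)\le C\,r^{-\eta}$.
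\end{itemize}
\end{Thm}

\begin{rem}
Two parts of the expected picture are not proved here. First, the theorems cover every limit point of the periodic ground states, but we do not show that the infinite system has only one ground state. Second, the exponents in (iii) are not optimal. The predicted decay is $r^{-1}(\log r)^{1/2}$ \cite{AGSZ}.
\end{rem}

\subsection{Organization}

Section \ref{SecAbs} collects the abstract facts about the two cones. Section \ref{SecRP} treats reflection positivity and proves Theorem \ref{ThmRP}. Section \ref{SecLY} proves the factorization inequality and Theorem \ref{ThmDom}. Section \ref{SecGap} proves Theorem \ref{ThmGap}. Section \ref{SecInf} is devoted to Theorems \ref{ThmPure} and \ref{ThmCrit}.

\section{Cones and order-preserving operators}\label{SecAbs}

\subsection{The cone of positive Hilbert--Schmidt operators}

Let $\h$ be a finite-dimensional Hilbert space. Let $\mathscr L^2(\h)$ be the space of operators on $\h$ with inner product $\Tr\,\xi^*\xi'$, and let $\Cone_{\rm r}$ be the cone of positive semidefinite elements. Put $\Lm(A)\xi=A\xi$ and $\Rm(A)\xi=\xi A$. Then $\Lm(A)\Rm(A^*)\unrhd0$ w.r.t.\ $\Cone_{\rm r}$.

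For lists $\mathsf a=(K;D_1,\dots,D_k)$ and $\mathsf a'=(K';D'_1,\dots,D'_k)$ of operators on $\h$, with $K$ and $K'$ self-adjoint, set
\[
H(\mathsf a,\mathsf a')=\Lm(K)+\Rm(K')-\sum_\nu\Lm(D_\nu)\Rm(D_\nu'^*).
\]
We assume that $H(\mathsf a,\mathsf a')$, $H(\mathsf a,\mathsf a)$ and $H(\mathsf a',\mathsf a')$ are self-adjoint, and we denote their lowest eigenvalues by $E(\cdot,\cdot)$. The next lemma is a form of the results in \cite{KLS,MOT}.

\begin{lemm}\label{Eng}
\begin{itemize}
\item[\rm(i)] $e^{-\beta H(\mathsf a,\mathsf a)}\unrhd0$ w.r.t.\ $\Cone_{\rm r}$ for all $\beta\ge0$.
\item[\rm(ii)] $2E(\mathsf a,\mathsf a')\ge E(\mathsf a,\mathsf a)+E(\mathsf a',\mathsf a')$.
\end{itemize}
\end{lemm}

\begin{proof}
(i) The operator $\Lm(e^{-tK})\Rm(e^{-tK})$ preserves $\Cone_{\rm r}$. So does $\exp(t\sum_\nu\Lm(D_\nu)\Rm(D_\nu^*))$, by its power series. Apply the Trotter formula.

(ii) Let $\xi$ be a normalized ground state of $H(\mathsf a,\mathsf a')$. Write $\xi=V\rho'$ with $V$ unitary and $\rho'\ge0$, and put $\rho=V\rho'V^*$. Then $\la\xi|\Lm(K)\xi\ra=\Tr\rho K\rho$ and $\la\xi|\Rm(K')\xi\ra=\Tr\rho'K'\rho'$. Moreover,
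\[
|\Tr\,\xi^*D\xi D'^*|=\big|\big\la\rho'^{1/2}D'\rho'^{1/2}\big|\rho'^{1/2}V^*DV\rho'^{1/2}\big\ra\big|
\le\tfrac12\Tr\rho D\rho D^*+\tfrac12\Tr\rho'D'\rho'D'^*.
\]
Hence $2E(\mathsf a,\mathsf a')\ge\la\rho|H(\mathsf a,\mathsf a)\rho\ra+\la\rho'|H(\mathsf a',\mathsf a')\rho'\ra$. Both $\rho$ and $\rho'$ are unit vectors.
\end{proof}

\subsection{Stable tensors}

Let $\D$ be the open unit disc and $\Pi$ the open right half-plane. A tensor $T=(T_a)_{a\in\{0,1\}^I}$ has the \emph{symbol} $\sum_aT_a\prod_{i\in I}z_i^{a_i}$. Vectors on qubits are tensors with one index per qubit. Operators have two indices per qubit, and the identity on one qubit has symbol $1+zw$.

We allow the entries of $T$ to be polynomials in two parameters $s$ and $t$. We call $T$ \emph{stable} if its symbol either vanishes identically or has no zero in $\Pi^2\times\D^I$. By Hurwitz's theorem, a limit of stable tensors of bounded degree is stable.

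\begin{lemm}[Asano \cite{Asa}]\label{Asano}
Tensor products of stable tensors are stable, and so is the contraction of two indices of a stable tensor. In particular, stability is preserved by products of operators, by their action on vectors, and by the bilinear pairing of vectors.
\end{lemm}

\begin{proof}
Only the contraction needs a proof. It replaces a symbol $\alpha_0+\alpha_1z+\alpha_2w+\alpha_3zw$ by $\alpha_0+\alpha_3$. Suppose that the symbol has no zero. Fix the other variables and put $z=w$. The resulting polynomial has no root in $\D$, so $\alpha_0\ne0$ and $|\alpha_3|\le|\alpha_0|$. Thus $\alpha_0+u\alpha_3$ has no zero for $0<u<1$. Let $u\to1$ and apply Hurwitz's theorem.
\end{proof}

\subsection{A factorization inequality for polynomials}

We use one result on stable polynomials. Borcea and Br\"and\'en \cite[Theorem 1.13]{BB} derived it from the theorem of Helton and Vinnikov \cite{HV}.
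\begin{quote}\itshape
If a real polynomial $P(u,v)$ has no zero with $\operatorname{Im}u>0$ and $\operatorname{Im}v>0$, then $P(u,v)=\pm\det(A_0+uA_1+vA_2)$, where the $A_i$ are real symmetric matrices and $A_1,A_2\ge0$.
\end{quote}

\begin{lemm}\label{Det}
Let $F(s,t)$ be a polynomial that has no zero in $\Pi^2$, is real on $(\im\R)^2$, and satisfies $F(0,0)=1$. Then $\kappa=\partial_s\partial_t\log F(0,0)$ is nonnegative, and
\[
|F(1,1)-F(1,0)F(0,1)|\le(e^\kappa-1)\,|F(1,0)F(0,1)| .
\]
\end{lemm}

\begin{proof}
Apply the quoted theorem to $P(u,v)=F(-\im u,-\im v)$. Since $P(0,0)=1$, the matrix $A_0$ is invertible. Put $K_{ik}=A_i^{1/2}A_0^{-1}A_k^{1/2}$ for $i,k\in\{1,2\}$. The identity $\det(1+XY)=\det(1+YX)$ gives
\[
F(s,t)=\det\begin{pmatrix}1+\im sK_{11}&\im sK_{12}\\ \im tK_{21}&1+\im tK_{22}\end{pmatrix}.
\]
For real $s$ and $t$, taking the Schur complement yields
\[
F(s,t)=F(s,0)F(0,t)\det\big(1+st\,(1+\im tK_{22})^{-1}K_{21}(1+\im sK_{11})^{-1}K_{12}\big).
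\]
Hence $\kappa=\Tr K_{21}K_{12}=\|K_{12}\|_2^2$. The two inverses are contractions, because $K_{11}$ and $K_{22}$ are self-adjoint. At $s=t=1$ the last factor is therefore $\det(1+Z)$ with trace norm $\|Z\|_1\le\kappa$. Finally, $|\det(1+Z)-1|\le e^{\|Z\|_1}-1$.
\end{proof}

\section{Reflection positivity of the ground state}\label{SecRP}

Throughout this section we assume {\bf (A)}.

\subsection{Expression of the Hamiltonian}

Cut the ring into the rungs $1,\dots,L/2$ and their images under $x\mapsto1-x$. Let $\h$ be the Hilbert space of the first half. Let $\vartheta$ be this reflection composed with complex conjugation. The map $u\otimes\vartheta v\mapsto|u\ra\la v|$ identifies the full Hilbert space with $\mathscr L^2(\h)$. It turns $A\otimes\vartheta A'\vartheta^{-1}$ into $\Lm(A)\Rm(A'^*)$.

By \eqref{Htilde}, $\tilde H=H(\mathsf a,\mathsf a)$. Here $K$ is the part of $\tilde H$ inside the first half. The $D_\nu$ are the operators $S^1_p$, $\im S^2_p$, $S^3_p$ with $p$ in rung $1$ or rung $L/2$. The same holds for every translate of the cut.

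\subsection{Proof of Theorem \ref{ThmRP} (i) and (ii)}

(i) By Lemma \ref{Eng}(i) and uniqueness, a nonzero multiple of $\tilde\psi$ lies in $\Cone_{\rm r}$. Hence $\lla A\otimes\vartheta A\vartheta^{-1}\rra\ge0$ for every $A$. We have $\mathcal UN_x\mathcal U^{-1}=\sum_jS^3_{x,j}$. Taking linear combinations of these operators for $A$, we see that the matrix $(G(x+y-1))_{x,y=1}^{L/2}$ is positive semidefinite. Its $2\times2$ minors give
\[
2G(2x+1)\le G(2x-1)+G(2x+3),\qquad 2G(2x)\le G(2x-1)+G(2x+1),
\]
whenever all arguments lie in $[1,L-1]$. So $G$ is convex on the odd integers of this interval, and each even value is at most the mean of its neighbors. Since $G(L-r)=G(r)$, the claim follows.

(ii) For a real function $g$ on $\Lambda$, let
\[
\tilde H(g)=\tilde H-\sum_{x,j}g_{x,j}\big(S^3_{x,j}-S^3_{x+1,j}\big)+\tfrac12\|g\|_2^2 ,
\]
with lowest eigenvalue $E(g)$. Consider a leg $\{p,p'\}$ that crosses the cut, with $p$ in the first half. Its terms containing $S^3$ or $g$ are
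\[
\tfrac12D^2-\tfrac12(S^3_p)^2-D\,S^3_{p'},\qquad D=S^3_p\mp g,
\]
where $g$ is the value on that leg and the sign depends on its orientation. Thus $\tilde H(g)=H(\mathsf a,\mathsf a')$, where $\mathsf a$ contains $D$, $\mathsf a'$ contains $S^3_p$, and the first two terms are included in $K$. In both $H(\mathsf a,\mathsf a)$ and $H(\mathsf a',\mathsf a')$ this leg contributes $-S^3_pS^3_{p'}$. Lemma \ref{Eng}(ii) therefore gives
\begin{equation}\label{refl}
2E(g)\ge E(g^+)+E(g^-).
\end{equation}
Here $g^\pm$ vanishes on the crossing legs, equals $g$ in one half, and equals minus the mirror image of $g$ in the other.

Call $g_{x,\cdot}$ a layer of $g$. Minimize $E$ over the finitely many functions each of whose layers is zero or, up to sign, a layer of $g$. Among the minimizers choose one with the fewest nonzero layers. If it has a nonzero layer, cut through that layer. By \eqref{refl} both reflected functions are minimizers, and one of them has fewer nonzero layers, which is impossible. Hence $E(g)\ge E(0)=E_0$. Conjugating with $\mathcal U^{-1}$ and taking $g_p=\epsilon_pf_p$ gives (ii). \qed

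\subsection{Exponential moments}

Let $h_x=\sum_j(S^1_{x,j}S^1_{x+1,j}+S^2_{x,j}S^2_{x+1,j})$, so that $\|h_x\|\le2nS^2$. For every complex function $\theta$ on $\Z_L$,
\begin{equation}\label{twist}
\tfrac12\big(e^{m(\theta)}He^{-m(\theta)}+e^{-m(\theta)}He^{m(\theta)}\big)-H=\sum_x\big(\cosh(\theta_{x+1}-\theta_x)-1\big)h_x .
\end{equation}
We regard a real function $\phi$ on $\Z_L$ as a function on $\Lambda$ that is constant on rungs. Then $Q(\phi)=m(\theta)$ with $\theta_x=\phi_x+\phi_{x-1}$. We write $(\nabla\phi)_x=\phi_{x+1}-\phi_x$, and norms of such functions are taken in $\ell^2(\Z_L)$.

\begin{lemm}\label{Expo}
Let $\phi(\tau)$, $0\le\tau\le T$, be a Lipschitz path with $\phi(T)=0$ and $|(\nabla\phi(\tau))_x|\le1$ for all $x$ and $\tau$. Then
\[
\log\big\|e^{\pm Q(\phi(0))}\psi\big\|\le C\int_0^T\big(\|\nabla\phi\|^2+\|\dot\phi\|^2\big)\,d\tau .
\]
\end{lemm}

\begin{proof}
Put $\chi=e^{\pm Q(\phi(\tau))}\psi$. Then $e^{\pm Q}\bar He^{\mp Q}\chi=0$. Take the real part of the inner product with $\chi$, and use \eqref{twist} together with $\cosh u-1\le u^2$ for $|u|\le2$. This gives
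\[
\la\chi|\bar H\chi\ra\le8nS^2\|\nabla\phi\|^2\|\chi\|^2 .
\]
By Theorem \ref{ThmRP}(ii),
\[
\Big|\frac{d}{d\tau}\log\|\chi\|\Big|=\frac{|\la\chi|Q(\dot\phi)\chi\ra|}{\|\chi\|^2}\le8nS^2\|\nabla\phi\|^2+\frac n2\|\dot\phi\|^2 .
\]
Now integrate, using $\|\chi\|=1$ at $\tau=T$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmRP} (iii)}

We use a complex rotation in the manner of McBryan and Spencer \cite{MS}. Let $2\le r\le L/2$ and $0<a\le1$. Put
\[
\phi_x(\tau)=a\max\Big\{0,\ \log\frac{r}{1+|x|+\tau}\Big\},\qquad 0\le\tau\le r,
\]
where $|x|$ is the distance to $0$ on the ring. Both $|\dot\phi_x|$ and $|(\nabla\phi)_x|$ are at most $2a/(1+|x|+\tau)$, and they vanish for $|x|>r$. Also $|(\nabla\phi)_x|\le a\log2$. With $Q=Q(\phi(0))=m(\theta)$, Lemma \ref{Expo} gives $\|e^{\pm Q}\psi\|\le r^{Ca^2}$.

We have $\theta_0\ge2a\log(r/2)$ and $\theta_r=0$. For $p$ in rung $0$ and $q$ in rung $r$,
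\[
2|\la S^3_pS^3_q\ra|=|\la S^+_pS^-_q\ra|=e^{-\theta_0}\big|\la e^Q\psi|S^+_pS^-_qe^{-Q}\psi\ra\big|\le Cr^{-2a+Ca^2}.
\]
Choose $a$ small and sum over $p$ and $q$. \qed

\subsection{Fluctuation of the magnetization}

For integers $\ell\geq1$ and $d>2\ell$, let $\Theta^{\ell,d}$ be the following trapezoid. It rises linearly from $0$ to $1$ on $[-\ell,\ell]$, equals $1$ on $[\ell,d-\ell]$, falls linearly to $0$ on $[d-\ell,d+\ell]$, and vanishes elsewhere. For $L\ge20\ell$ we put
\[
V(\ell)=\big\la m(\Theta^{\ell,4\ell})^2\big\ra .
\]

\begin{lemm}\label{Var}
$V(\ell)\le C$.
\end{lemm}

\begin{proof}
Write $\Theta=\Theta^{\ell,4\ell}$ and $\phi_x=(\Theta_x+\Theta_{x+1})/4$. Then $Q(\phi)=m(\Theta)+\frac14m(\Delta\Theta)$, where $\Delta$ is the second difference, and $\|m(\Delta\Theta)\|\le2nS/\ell$. Apply Lemma \ref{Expo} to the path $(1-\tau/\ell)\phi$, $0\le\tau\le\ell$. Since $\|\phi\|^2\le C\ell$ and $\|\nabla\phi\|^2\le C/\ell$, we obtain $2\la Q(\phi)^2\ra\le\la\cosh2Q(\phi)\ra\le C$.
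\end{proof}

\section{The Lee--Yang cone}\label{SecLY}

In this section $H$ is any Hamiltonian of the form \eqref{Ham}.

\subsection{Statement of the result}

We realize each spin on the symmetric subspace of $2S$ qubits. Let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices, with $\sigma^3|0\ra=|0\ra$. For $g\in M_2(\C)$, let $\pi(g)$ be the restriction of $g^{\otimes2S}$ to the symmetric subspace. Define
\[
\mathscr B=\big\{\im b_0+\lambda\sigma^3+\im b_1\sigma^1+\im b_2\sigma^2\ :\ b_0,b_1,b_2,\lambda\in\R,\ \ (b_1^2+b_2^2)^{1/2}\le\lambda\big\}.
\]
For $B\in\mathscr B$ we put
\[
\dot B=\frac d{ds}\pi(1+sB)\Big|_{s=0}=2\im Sb_0+2\lambda S^3+2\im b_1S^1+2\im b_2S^2 .
\]

\begin{Prop}\label{Fact}
Let $B_p,B'_p\in\mathscr B$ for $p\in\Lambda$, and put
\[
W=\bigotimes_p\pi(1+B_p),\qquad W'=\bigotimes_p\pi(1+B'_p).
\]
For every $\tau\ge0$, the number $\kappa=\sum_{p,q}\lla\dot B_p;\dot B'_q\rra_\tau$ is nonnegative, and
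\[
\big|\lla W;W'\rra_\tau\big|\le(e^\kappa-1)\,\big|\lla W\rra\lla W'\rra\big| .
\]
\end{Prop}

\begin{proof}[Proof of Theorem \ref{ThmDom} assuming Proposition \ref{Fact}]
The set $\mathscr B$ has nonempty interior in the real span of $\im,\sigma^3,\im\sigma^1,\im\sigma^2$, and these four matrices form a complex basis of $M_2(\C)$. So a linear functional that vanishes on $\pi(1+\mathscr B)$ vanishes on $\pi(g)$ for all $g$. Since $\pi$ is irreducible on $SU(2)$, the functional is zero. We can therefore fix a basis of the one-site operators that consists of operators $\pi(1+B)$ with $B\in\mathscr B$.

Expand $\mathcal UA\mathcal U^{-1}$ and $\mathcal UA'\mathcal U^{-1}$ in products of these basis elements over $X$ and $Y$. Apply Proposition \ref{Fact} to each pair of products, with $B_p=0$ outside $X$ and $B'_q=0$ outside $Y$. By \eqref{SU2}, $\kappa$ is at most a constant times $\max_{p\in X,q\in Y}|\la S^3_p;S^3_q\ra_\tau|$. This maximum is at most $S^2$, so $e^\kappa-1$ obeys a bound of the same form.
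\end{proof}

\subsection{The semigroup preserves the cone}

Let $\Cone_{\rm LY}$ be the cone of stable vectors on the $2S|\Lambda|$ qubits. Let $\Phi=|00\ra+|11\ra$. On two qubits,
\[
-\tfrac14(\sigma^1\otimes\sigma^1-\sigma^2\otimes\sigma^2+\sigma^3\otimes\sigma^3)=\tfrac14-\tfrac12|\Phi\ra\la\Phi| .
\]
Hence $\tilde H$ extends to the qubit space as a constant minus a positive combination of two-qubit operators $|\Phi\ra\la\Phi|$. The extension leaves the product of the symmetric subspaces invariant. The next lemma is a version of the theorem of \cite{Asa,SF}.

\begin{lemm}\label{LYsemi}
The operator $e^{-\beta\tilde H}$ is stable for all $\beta\geq0$. Consequently $e^{-\beta\tilde H}\unrhd0$ w.r.t.\ $\Cone_{\rm LY}$, and $\tilde\psi\in\Cone_{\rm LY}$.
\end{lemm}

\begin{proof}
By the Trotter formula and Lemma \ref{Asano}, it suffices to show that $1+u|\Phi\ra\la\Phi|$ is stable for $u\ge0$. Its symbol is
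\[
(1+z_1w_1)(1+z_2w_2)+u(1+z_1z_2)(1+w_1w_2)=(1+z_1z_2)(1+z_2w_2)\{\mu(z_1)+u\,\mu(w_2)\},
\]
where $\mu(\zeta)=(1+\zeta w_1)/(1+\zeta z_2)$. For $w_1,z_2\in\D$, the set $\mu(\D)$ is a disc or a point, and it does not contain $0$. By convexity, $\mu(z_1)+u\mu(w_2)\ne0$ for $z_1,w_2\in\D$.

The vector $\Omega=|0\cdots0\ra$ has symbol $1$, so it lies in $\Cone_{\rm LY}$. By Proposition \ref{MLM}, $e^{-\beta(\tilde H-E_0)}\Omega$ converges to a positive multiple of $\tilde\psi$.
\end{proof}

\begin{lemm}\label{LYone}
For $B\in\mathscr B$, the operators $1+sB$ and $1+tB$ are stable.
\end{lemm}

\begin{proof}
Put $b=b_1+\im b_2$. The symbol of $B$ is
\[
B(z,w)=\im b_0(1+zw)+\lambda(1-zw)+\im(bz+\bar bw).
\]
For $z,w\in\D$ we compute
\begin{align*}
|1+zw|^2\RE\frac{B(z,w)}{1+zw}&=\lambda(1-|zw|^2)+(1-|w|^2)\RE(\im bz)+(1-|z|^2)\RE(\im\bar bw)\\
&\ge\lambda(1-|zw|)(1-|z|)(1-|w|)\ge0 .
\end{align*}
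For $s\in\Pi$ we also have $\RE s^{-1}>0$. Hence the symbol $s(1+zw)\{s^{-1}+B(z,w)/(1+zw)\}$ of $1+sB$ has no zero.
\end{proof}

\subsection{Proof of Proposition \ref{Fact}}

Let $W(s)=\bigotimes_p(1+sB_p)^{\otimes2S}$, define $W'(t)$ in the same way, and put
\[
F(s,t)=\big\la\tilde\psi\big|W(s)\,e^{-\tau(\tilde H-E_0)}\,W'(t)\tilde\psi\big\ra .
\]
Since $\tilde\psi$ is real, the inner product is a bilinear pairing. By Lemmas \ref{Asano}, \ref{LYsemi} and \ref{LYone}, $F$ is stable. As $F(0,0)=1$, it has no zero in $\Pi^2$.

Let $\mathcal J$ be complex conjugation followed by $\sigma^1$ on every qubit. This antiunitary operator commutes with $\tilde H$. It preserves nonnegativity of coefficients, so it fixes $\tilde\psi$ by Proposition \ref{MLM}. It commutes with $\im\sigma^3$, $\sigma^1$ and $\sigma^2$ on each qubit, and hence with $W(s)$ and $W'(t)$ for imaginary $s$ and $t$. Therefore $F$ is real on $(\im\R)^2$.

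Finally, $F(1,0)=\lla W\rra$, $F(0,1)=\lla W'\rra$ and $\partial_s\partial_t\log F(0,0)=\kappa$. Lemma \ref{Det} completes the proof. \qed

\section{The spectral gap: proof of Theorem \ref{ThmGap}}\label{SecGap}

(i) Clearly $\gamma\le E_{\rm t}-E_0$. Since $\psi$ is a singlet, $S^3_q\psi$ has total spin $1$. Hence
\[
|\la S^3_p;S^3_q\ra_\tau|\le S^2e^{-\tau(E_{\rm t}-E_0)}.
\]
Let $\varphi$ be a normalized eigenvector of $\bar H$ with eigenvalue $\gamma$, and put $A=|\varphi\ra\la\psi|$. Theorem \ref{ThmDom} with $X=Y=\Lambda$ gives
\[
e^{-\tau\gamma}=\la A^*;A\ra_\tau\le C_{A^*,A}\,S^2e^{-\tau(E_{\rm t}-E_0)} .
\]
Let $\tau\to\infty$.

(ii) For a constant function $f$ we have $Q(f)=2f\sum_pS^3_p$. Evaluate Theorem \ref{ThmRP}(ii) in a triplet state of energy $E_{\rm t}$ with $\sum_pS^3_p=1$. This gives $E_{\rm t}-E_0\ge2f-nLf^2/2$. Take $f=2/(nL)$ and use (i).

(iii) It remains to recall the argument of \cite{LSM,AL}. Let $U=\exp(\frac{2\pi\im}L\sum_{x=1}^Lx\,m_x)$. Under {\bf (B)} we have $e^{2\pi\im m_x}=-1$. So translation by one rung maps $U$ to $-U$ on the subspace $\sum_xm_x=0$. Hence $U\psi$ and $U^*\psi$ are orthogonal to $\psi$. By \eqref{twist},
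\[
\gamma\le\Big(\cos\frac{2\pi}L-1\Big)\sum_x\la h_x\ra\le\frac{2\pi^2}{L^2}\cdot\frac23\,nLS(S+1).
\]
In the last step we used \eqref{SU2} and $\bS_p\cdot\bS_q\ge-S(S+1)$. \qed

\section{The infinite chain}\label{SecInf}

We use a standard fact. The finite-volume dynamics converges in norm on local operators \cite[Section 6.2]{BR}. So, along the sequence that defines $\omega$, the spectral measure of $\bar H$ in $A\psi$ converges weakly to that of $H_\omega$ in $A\Omega_\omega$, for every local $A$. The imaginary-time correlations therefore converge. Put
\[
k_p(\tau)=\la S^3_p\Omega_\omega|e^{-\tau H_\omega}S^3_p\Omega_\omega\ra .
\]
For $A$ supported in $X$, Theorem \ref{ThmDom} and the Schwarz inequality give
\begin{equation}\label{domInf}
0\le\la A\Omega_\omega|e^{-\tau H_\omega}A\Omega_\omega\ra-|\omega(A)|^2\le C_A\max_{p\in X}k_p(\tau).
\end{equation}

\subsection{Proof of Theorem \ref{ThmPure}}

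Part (i) follows from Theorem \ref{ThmDom} at $\tau=0$, \eqref{DefG} and Theorem \ref{ThmRP}(iii).

For (ii), we first show that $k_p(\tau)\to0$ as $\tau\to\infty$. We may take $p=(0,j)$, and we work on a finite ring. Let $s_x=\epsilon_{x,j}S^3_{x,j}$ and $\bar s=\ell^{-1}\sum_{x=0}^{\ell-1}s_x$, where $\ell\le L/2$. Theorem \ref{ThmRP}(iii) gives $\|\bar s\psi\|^2\le C\ell^{-\eta}$. Moreover,
\[
s_0-\bar s=\sum_{x=0}^{\ell-1}\Big(1-\frac{x+1}\ell\Big)(s_x-s_{x+1})=Q(f)\qquad\text{with }\|f\|_2^2\le\ell .
\]
The vector $Q(f)\psi$ is orthogonal to $\psi$. By Theorem \ref{ThmRP}(ii), $\bar H-uQ(f)\ge-\frac12u^2\|f\|_2^2$ for real $u$. Second-order perturbation theory in $u$ yields
\[
\la Q(f)\psi|\bar H^{-1}Q(f)\psi\ra\le\tfrac12\|f\|_2^2 .
\]
Since $e^{-x}\le1/x$ for $x>0$, we conclude that
\[
\la S^3_p;S^3_p\ra_\tau=\|e^{-\tau\bar H/2}s_0\psi\|^2\le C\ell^{-\eta}+\ell/\tau .
\]
Let $L\to\infty$, then $\tau\to\infty$, then $\ell\to\infty$. This shows that $k_p(\tau)\to0$.

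By \eqref{domInf}, the projection of $A\Omega_\omega$ onto $\ker H_\omega$ is $\omega(A)\Omega_\omega$ for every local $A$. Hence $\ker H_\omega=\C\Omega_\omega$. For a ground state, $e^{\im tH_\omega}$ belongs to the von Neumann algebra generated by the GNS representation \cite[Proposition 5.3.19]{BR}. So every element of the commutant maps $\Omega_\omega$ to a multiple of itself. By cyclicity it is a scalar, and $\omega$ is pure. \qed

\subsection{Local twists}

From now on we assume {\bf (A)} and {\bf (B)}. Following \cite{AL}, put
\[
U_\ell=\exp\Big(\im\sum_{x=-\ell}^{\ell}\theta_xm_x\Big),\qquad\theta_x=\frac{\pi(x+\ell)}{\ell}.
\]
Let $U_{\ell,d}$ be the translate of $U_\ell$ by $d$ rungs.

\begin{lemm}\label{Twist}
Let $d>2\ell$ and $L>d+2\ell+1$. Then $\la U_\ell\ra=0$ and
\begin{equation}\label{UU}
\big|\la U_\ell U_{\ell,d}^*\ra\big|\ge1-2\pi^2\big\la m(\Theta^{\ell,d})^2\big\ra .
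\end{equation}
The same holds for $\omega$.
\end{lemm}

\begin{proof}
Combine the reflection $x\mapsto-x$ with the rotation by $\pi$ about the $1$-axis. This is a symmetry of $H$, and it maps $m_x$ to $-m_{-x}$. Since $\theta_{-x}=2\pi-\theta_x$, it maps $U_\ell$ to $(-1)^{2\ell+1}U_\ell$. Hence $\la U_\ell\ra=0$. Next, $U_\ell U_{\ell,d}^*=(-1)^d\exp(2\pi\im\,m(\Theta^{\ell,d}))$. Now use $\cos u\ge1-u^2/2$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmCrit} (i) and (ii)}

(i) Suppose that the claim fails. The vectors $S^3_p\Omega_\omega$ are orthogonal to $\ker H_\omega$, and there are only $n$ sites up to translation. So there is $\varepsilon>0$ with $k_p(\tau)\le S^2e^{-\varepsilon\tau}$ for all $p$. By \eqref{domInf}, $H_\omega\ge\varepsilon$ on the orthogonal complement of $\Omega_\omega$. On the other hand, $U_\ell\Omega_\omega$ and $U_\ell^*\Omega_\omega$ are unit vectors in this complement. By \eqref{twist}, their mean energy is at most $C/\ell$. This is a contradiction for large $\ell$.

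(ii) The argument follows the dichotomy of \cite{AN}, with Theorem \ref{ThmPure} excluding the ordered alternative. Put $\varrho(s)=\omega(m_0m_s)$, so that $|\varrho(s)|\le G_\omega(s)$. Suppose that $\sum_s|s|G_\omega(s)<\infty$. Then $\varrho$ is summable, and by dominated convergence
\[
\omega\big(m(\Theta^{\ell,4\ell})^2\big)\big/\|\Theta^{\ell,4\ell}\|^2\longrightarrow\sum_s\varrho(s)\qquad(\ell\to\infty).
\]
By Lemma \ref{Var} this limit is $0$. For $\Theta=\Theta^{\ell,d}$ it follows that
\[
\omega\big(m(\Theta)^2\big)=-\frac12\sum_s\varrho(s)\sum_x(\Theta_{x+s}-\Theta_x)^2\le\sum_s|s|\,G_\omega(s)\min\Big\{1,\frac{|s|}{2\ell}\Big\}.
\]
The right-hand side does not depend on $d$ and tends to $0$ as $\ell\to\infty$. By \eqref{UU}, there is an $\ell$ such that $|\omega(U_\ell U_{\ell,d}^*)|\ge1/2$ for all $d>2\ell$. But Theorem \ref{ThmPure}(i) and $\omega(U_\ell)=0$ imply that this quantity tends to $0$ as $d\to\infty$. \qed

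\subsection{Proof of Theorem \ref{ThmCrit} (iii)}

The upper bound follows from Theorem \ref{ThmRP}(iii). For the lower bound, let $r$ be odd and let $M\ge3$ be an integer, to be chosen depending only on $n$ and $S$. Put $\ell=Mr$ and $R=M^2r$, and let $L\ge20R$. We show that $G(r)\ge cr^{-4}$. We may assume that
\begin{equation}\label{small}
G(r)\le R^{-2},
\end{equation}
since otherwise there is nothing to prove.

\subsubsection*{\it Step 1: The magnetization hardly fluctuates at scale $\ell$}

For $r\le k\le R$, let $\Theta=\Theta^{k,4k}$ and $a_k(s)=\sum_x\Theta_x\Theta_{x+s}$. Then $V(k)=\sum_s\la m_0m_s\ra\,a_k(s)$. We claim that
\begin{equation}\label{auto}
a_k(s)=\frac{10k}3+\frac{1-3s^2}{6k}+\frac{|s|^3-|s|}{12k^2},\qquad|s|\le k .
\end{equation}
Indeed, $\Delta\Theta=(\delta_{-k}-\delta_k-\delta_{3k}+\delta_{5k})/(2k)$, so $\Delta^2a_k=k^{-2}\delta_0$ for $|s|<2k$. The right-hand side of \eqref{auto} solves the same equation. Both sides are even, and direct summation shows that they agree at $s=0$ and $s=1$.

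By \eqref{auto}, the terms of $V(k)$ with $|s|<r$ add up to
\[
P(k)=\alpha_1\frac kR+\alpha_2\frac rk+\alpha_3\frac{r^2}{k^2},
\]
where the $\alpha_i$ do not depend on $k$. For the other terms we use $|\la m_0m_s\ra|\le G(s)\le G(r)$, which follows from Theorem \ref{ThmRP}(i). Since $\sum_sa_k(s)=16k^2$, \eqref{small} gives
\[
|V(k)-P(k)|\le16k^2/R^2 .
\]
By Lemma \ref{Var}, $|P(k)|\le C_0$ for $r\le k\le R$, where $C_0$ does not depend on $M$.

The cases $k=r$ and $k=2r$ give $|\alpha_2|+|\alpha_3|\le11C_0+19|\alpha_1|/M^2$. The case $k=R$ gives $|\alpha_1|\le C_0+(|\alpha_2|+|\alpha_3|)/M^2$. As $M\ge3$, all three coefficients are bounded by an absolute multiple of $C_0$. Taking $k=\ell$, we find $V(\ell)\le C/M$. We now fix $M$ so that $2\pi^2V(\ell)\le1/4$. Then \eqref{UU} gives
\begin{equation}\label{order}
\big|\la U_\ell U^*_{\ell,4\ell}\ra\big|\ge3/4 .
\end{equation}

\subsubsection*{\it Step 2: Application of the factorization inequality}

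Let $I=[-\ell,\ell]$, $I'=[3\ell,5\ell]$ and $\delta=1/(100nS\ell)$. Put
\[
A=\exp\Big(\delta\sum_{x\in I}N_x\Big)U_\ell,\qquad A'=\exp\Big(\delta\sum_{x\in I'}N_x\Big)U^*_{\ell,4\ell}.
\]
Each of the two exponents has norm at most $0.03$. Hence Lemma \ref{Twist} and \eqref{order} give
\begin{equation}\label{numbers}
|\la A\ra|\le0.04,\qquad|\la A'\ra|\le0.04,\qquad|\la AA'\ra|\ge0.68 .
\end{equation}
After conjugation with $\mathcal U$, both operators are tensor products of factors $\pi(e^{\zeta\sigma^3/2})$ with $\RE\zeta=\delta$. The matrix $e^{\zeta\sigma^3/2}$ is a nonzero multiple of $1+\im b_0+\lambda\sigma^3$, where $(1+\im b_0)/\lambda=\coth(\zeta/2)$. Since
\[
\RE\coth\frac\zeta2=\frac{\sinh\delta}{\cosh\delta-\cos(\operatorname{Im}\zeta)}\ge\tanh\frac\delta2 ,
\]
we have $0<\lambda\le\coth(\delta/2)\le3/\delta$.

The inequality in Proposition \ref{Fact} is unchanged when $W$ and $W'$ are multiplied by scalars. At $\tau=0$ it gives $|\la AA'\ra|\le e^\kappa|\la A\ra\la A'\ra|$, with
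\[
\kappa\le\frac{36}{\delta^2}\sum_{x\in I}\sum_{y\in I'}G(y-x)\le C\ell^4G(r).
\]
The last step uses Theorem \ref{ThmRP}(i) again. By \eqref{numbers} we must have $\kappa\ge1$. Therefore $G(r)\ge c\ell^{-4}=cM^{-4}r^{-4}$. Letting $L\to\infty$ completes the proof. \qed

\end{document}
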